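\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand\R{{\mathbf{R}}}
\newcommand\M{{\operatorname{M}}}
\newcommand\E{{\operatorname{E}}}
\renewcommand\Im{\operatorname{Im}}
\renewcommand\Re{\operatorname{Re}}
\newcommand\eps{{\varepsilon}}
\newcommand\dist{\operatorname{dist}}
\newcommand\Hess{\operatorname{Hess}}
\newcommand\Av{\operatorname{Av}}
\newcommand\Vir{{\mathcal{V}}}
\newcommand\HH{{\mathcal{H}}}
\newcommand\NN{{\mathcal{N}}}
\newcommand\bu{{\mathbf{u}}}
\newcommand\bv{{\mathbf{v}}}
\newcommand\bF{{\mathbf{F}}}
\newcommand\bN{{\mathbf{N}}}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}

\begin{document}

\title[Attractors and soliton resolution for NLS with potential]{Global attractors and soliton resolution for non-radial defocusing Schr\"odinger equations with potential}
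\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider arbitrary solutions in $H=H^1(\R^d)$ of $iu_t+\Delta u=|u|^{p-1}u+Vu$, where $p$ is mass-supercritical and energy-subcritical and the real potential $V$ decays faster than $|x|^{-2}$. No symmetry is assumed. For $d\ge5$ we show that every solution, after a free wave is removed, converges in $H$ to one compact set that does not depend on the data. Tao proved this for radial solutions when $d\ge11$. Both the dimension and the decay exponent are sharp. In every dimension $d\ge1$ we obtain an attractor of bounded energy, with convergence in $\dot H^1\cap L^{p+1}$. Finally, for a class of wells just deep enough to bind, and $d\ge9$, we prove the soliton resolution conjecture for all data in $H$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the long-time behaviour of solutions to the non-linear Schr\"odinger equation (NLS)
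\begin{equation}\label{nls}
iu_t+\Delta u=|u|^{p-1}u+Vu
\end{equation}
on $\R^d$, $d\ge1$. We assume that $p>1+\frac4d$, that $p<1+\frac4{d-2}$ if $d\ge3$, and that $V\in C^1(\R^d)$ is real with
\begin{equation}\label{Vhyp}
|V(x)|+\langle x\rangle|\nabla V(x)|\le C\langle x\rangle^{-\sigma}\quad\text{for some }\sigma>2.
\end{equation}
The operator $-\Delta+V$ may have eigenvalues and a zero resonance. For data in $H:=H^1(\R^d)$ there is a unique solution $u\in C(\R;H)$. It conserves the mass and the energy
$$\M(u):=\int|u|^2\,dx,\qquad \E(u):=\int\frac12|\nabla u|^2+\frac12V|u|^2+\frac1{p+1}|u|^{p+1}\,dx,$$
so $\sup_t\|u(t)\|_H$ is bounded in terms of $\|u(0)\|_H$; see \cite{caz}. The word \emph{solution} will always refer to this class. For $a\in C_0^\infty(\R^d)$ one has the virial identity
\begin{equation}\label{virial}
\partial_t\,2\int\nabla a\cdot\Im(\overline u\nabla u)\,dx=\Vir_a(u(t)),
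\end{equation}
where
$$\Vir_a(f):=\int4\Hess(a)(\nabla f,\overline{\nabla f})+2\frac{p-1}{p+1}\Delta a\,|f|^{p+1}-(\Delta^2a+2\nabla a\cdot\nabla V)|f|^2\,dx.$$

When $V=0$, every solution is asymptotic in $H$ to a free wave in each time direction. This is due to Ginibre and Velo \cite{gv} for $d\ge3$ and to Nakanishi \cite{nak1} for $d=1,2$. When $-\Delta+V$ has a negative eigenvalue there are non-linear bound states $e^{i\omega t}Q$, see \cite{rw}. The soliton resolution conjecture predicts that every solution is then asymptotic to the sum of a free wave and a bound state with modulated phase.

Building on \cite{tao07}, Tao \cite{tao08} proved a weak form of this prediction. If $d\ge11$ and $V\in C_0^\infty$, then every spherically symmetric solution, minus a free wave, approaches a compact subset of $H$ that is independent of the solution. He outlined refinements aimed at $d\ge9$ and $d\ge7$, conjectured the result for $d\ge5$, and raised the problem of removing the symmetry \cite[Section 5]{tao08}. Our first theorem settles both questions. Put
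$$\|f\|_X:=\|\nabla f\|_2+\|f\|_{p+1},$$
and let $K$ be the set of $f\in H$ whose orbit $\{u(t):t\in\R\}$ under \eqref{nls} is precompact in the norm of $X$. This set is invariant under the flow.

\begin{theorem}[Global compact attractor]\label{main}
Let $d\ge5$. Then $K$ is compact in $H$, and for every solution $u$ there is $u_+\in H$ such that
$$\dist_H(u(t)-e^{it\Delta}u_+,K)\to0\quad\text{as }t\to+\infty.$$
\end{theorem}

Neither $d\ge5$ nor $\sigma>2$ can be relaxed.

\begin{proposition}[Sharpness]\label{sharp}
Suppose that $-\Delta+V$ has a negative eigenvalue. Assume either that $d\le4$ and \eqref{Vhyp} holds, or that $d\ge5$ and $V$ is smooth and equal to $-\frac{d(d-4)}4|x|^{-2}$ for large $|x|$. Then \eqref{nls} has bound states of arbitrarily large mass. In particular, no bounded subset of $H$ has the attracting property in Theorem \ref{main}.
\end{proposition}

For the cubic equation in $\R^3$, the unboundedness of the mass is already recorded in \cite{nak2}. The energy, in contrast, obeys a universal bound in every dimension.

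\begin{theorem}[Attractor of bounded energy]\label{alldim}
Let $d\ge1$. Then $K$ is bounded in $X$, and each set $K_m:=\{f\in K:\M(f)\le m\}$ is compact in $X$. For every solution $u$ there is $u_+\in H$ such that
$$\dist_X(u(t)-e^{it\Delta}u_+,K_{\M(u)})\to0\quad\text{as }t\to+\infty.$$
\end{theorem}

For $d\ge5$, what remains of the soliton resolution conjecture is essentially the identification of $K$. We cannot do this for general $V$, but we can for wells near the threshold of binding. Let $Q_m$ be the non-negative minimiser of $\E$ on $\{\M\le m\}$; see Section \ref{ground-sec}.

\begin{theorem}[Soliton resolution]\label{resolution}
Let $d\ge9$. Let $W\in C_0^\infty(\R^d)$ be radial, non-negative and not identically zero, with $r^2W(r)$ first non-decreasing and then non-increasing. Let $\gamma_0$ be the largest number such that $-\Delta-\gamma_0W\ge0$. There is $\gamma_1>\gamma_0$ such that, for $V=-\gamma W$ with $\gamma_0<\gamma<\gamma_1$,
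$$K=\{e^{i\theta}Q_m:\theta\in\R,\ 0\le m\le m_*\}$$
for some $0<m_*<\infty$. Every solution $u$ has the form
$$u(t)=e^{it\Delta}u_++e^{i\theta(t)}Q_m+o_H(1)\quad\text{as }t\to+\infty,$$
with $u_+\in H$, $\theta(t)\in\R$ and $m=\M(u)-\M(u_+)\in[0,m_*]$.
\end{theorem}

An example is the bump function $W=\exp(-1/(1-|x|^2))$ on the unit ball. The data in Theorem \ref{resolution} may be arbitrarily large and need not be radial. The earlier results of this type for \eqref{nls} that we know of assume small data \cite{sw,gnt} or small mass \cite{nak2,mms}.

There is further work related to Theorems \ref{main} and \ref{alldim}. Decompositions into a free wave and a localised or weakly localised part, with bounds depending on the solution, were obtained for radial solutions or spatially decaying interactions in \cite{tao04,ls,swu,ss2}. For $d\ge5$ and no potential, \cite{tao07} gives compactness up to several translations for non-radial solutions. The closest result in low dimensions is that of Soffer and Stewart \cite{ss}. They treat \eqref{nls} for $d=1$, allowing $V$ to depend on time, and confine the kinetic energy of the remainder to a sublinearly growing region (at best $|x|\le t^{1/3+}$). They expect that this energy does not spread at all, which Theorem \ref{alldim} confirms for our potentials. Scattering inside spacetime cones is studied in \cite{jia,hjw}.

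The proof has three parts. First we bound Strichartz norms of $u$ outside any cone $|x|\le\nu|t-t_0|$, uniformly in $t_0$. The idea of an exterior interaction Morawetz estimate is due to \cite{ss}; see also \cite{yzl}. We obtain one in all dimensions by inserting a convex weight, of the type used by Yafaev \cite{yaf} in $N$-body scattering, into the two-particle virial identity of \cite{ckstt,pv}. Compactness then comes from a decomposition into incoming and outgoing waves, as in \cite{enss,tao04}, and from the double Duhamel argument of \cite{tao07}.

Next we bound $K$. As in \cite{tao08} we use the weights $|x|^2$ and $|x|^4$ together with Hardy's inequality. However, we lower the exponent of the second weight so slowly that positivity is never lost. No a priori spatial decay is then needed, and this removes the restriction $d\ge11$.

Finally, for Theorem \ref{resolution}, a weight adapted to the ground state of frequency zero shows that this state has the largest mass in $K$. Every element of $K$ can therefore be compared with a ground state of the same mass, and a contraction argument shows that the two agree up to a phase.

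\subsection{Notation and standard facts}

Implied constants may depend on $d,p,V$; further dependence is indicated by subscripts. We write $\delta$ for a positive exponent that may change from line to line. Let $2^*:=\frac{2d}{d-2}$ if $d\ge3$ and $2^*:=\infty$ otherwise, and let $q:=\frac{2(d+2)}d$. Bold letters denote a function together with its gradient, so that $\bu=(u,\nabla u)$. We put $F:=|u|^{p-1}u$ and $N:=F+Vu$.

We use the Strichartz estimates \cite{kt} and two facts from the local theory \cite{caz}. First, if $\sup_t\|u(t)\|_H\le A$ then
\begin{equation}\label{local}
\|\bu\|_{L^q([t,t+1]\times\R^d)}\lesssim_A1\quad\text{for all }t.
\end{equation}
Second, distributional solutions in $L^\infty_tH$ are unique. By the Rellich and Arzel\`a--Ascoli theorems, it follows that the flow is \emph{weakly continuous}: if $u_n(0)\rightharpoonup u(0)$ in $H$, then $u_n(t)\rightharpoonup u(t)$ for each $t$. The same holds if $u_n$ solves the equation with potential $V(\cdot+x_n)$, where $|x_n|\to\infty$, and $u$ solves the equation with no potential.

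\section{Reduction to a quasi-Liouville theorem}

Theorems \ref{main} and \ref{alldim} follow from the next two results.

\begin{theorem}[Local compactness]\label{compact}
For every solution $u$, the weak limits $u_\pm$ of $e^{-it\Delta}u(t)$ as $t\to\pm\infty$ exist in $H$. Given $A>0$ and $\phi_\pm\in H$, let $\mathcal F$ be the set of solutions with $\sup_t\|u(t)\|_H\le A$ and $u_\pm=\phi_\pm$. Then
$$\{u(t)-e^{it\Delta}\phi_+:u\in\mathcal F,\ t\ge0\}$$
is precompact in $X$. If $d\ge5$, it is precompact in $H$.
\end{theorem}

If $u(0)\in K$, then $\nabla u(t)$ stays in a compact subset of $L^2$. Free waves tend weakly to zero, so $\nabla u_\pm=0$ and hence $u_\pm=0$. Theorem \ref{compact} therefore shows that every $H$-bounded subset of $K$ is precompact in $X$, and in $H$ if $d\ge5$.

\begin{theorem}[Quasi-Liouville theorem]\label{quasi}
The set $K$ is bounded in $X$. If $d\ge5$, it is bounded in $H$.
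\end{theorem}

\begin{proof}[Proof of Theorems \ref{main} and \ref{alldim}]
By Theorem \ref{quasi}, $K_m$ is bounded in $H$, and hence precompact in $X$. If $f_n\in K_m$ converges in $X$ to $f$, then $f_n\rightharpoonup f$ in $H$. By weak continuity the orbit of $f$ lies in the $X$-closure of $K_m$, so $f\in K_m$. Thus $K_m$ is compact in $X$, and in $H$ if $d\ge5$. In the latter case $K=K_m$ for large $m$.

Let $u$ be a solution and $v(t):=u(t)-e^{it\Delta}u_+$. Every sequence $t_n\to+\infty$ has a subsequence along which $v(t_n)$ converges to some $f$ in $X$ (in $H$ if $d\ge5$). Then $u(t_n)\rightharpoonup f$, so $\M(f)\le\M(u)$. By weak continuity, the solution with data $f$ is at time $t$ the weak limit of $u(t_n+t)$, and hence of $v(t_n+t)$. Its orbit thus lies in the $X$-closure of $v([0,\infty))$, which is compact. So $f\in K_{\M(u)}$.
\end{proof}

\section{Spacetime bounds outside cones}

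In this section and the next, $u$ is a solution with $\sup_t\|u(t)\|_H\le A$. Constants may depend on $A$, but not otherwise on $u$. For a spacetime region $\Omega$ and a time interval $I$, let
$$\mu(\Omega):=\sup_{(t,z)\in\Omega}\|u(t)\|_{L^2(B(z,1))},\qquad \Gamma_\nu(I):=\{(t,x):t\in I,\ |x|\ge\nu|t|\}.$$
Our aim is the following estimate.

\begin{proposition}[Exterior Strichartz bound]\label{exterior}
For all $\nu>0$ and $t_0\in\R$,
$$\|\bu\|_{L^q(\{|x|\ge\nu|t-t_0|\})}\lesssim_\nu1.$$
\end{proposition}

We need three lemmas.

\begin{lemma}[Non-linear estimates]
If $\Omega'$ contains $\{t\}\times B(z,1)$ for every $(t,z)\in\Omega$, then
\begin{equation}\label{nonlin}
\|\bF\|_{L^{q'}(\Omega)}\lesssim\mu(\Omega)^\delta\|\bu\|_{L^q(\Omega')}^{1+4/d}.
\end{equation}
Also, for $0<\tau\le1$,
\begin{equation}\label{short}
\|\bF\|_{L^{q'}([t,t+\tau]\times\R^d)}\lesssim\tau^\delta.
\end{equation}
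\end{lemma}

\begin{proof}
Let $q_0:=(p-1)(d+2)/2>q$. On any region, H\"older's inequality gives $\|\bF\|_{q'}\lesssim\|\bu\|_q\|u\|_{q_0}^{p-1}$. Since $p$ is energy-subcritical, we can choose $q_2$ with
$$\max\big(2,d(q_0-q)/q\big)<q_2<\min(2^*,q_0).$$
The Gagliardo--Nirenberg inequality then reads $\|f\|_{q_0}\lesssim\|\mathbf f\|_q^\alpha\|f\|_{q_2}^{1-\alpha}$ with $0<\alpha<q/q_0$. Used on $\R^d$ with \eqref{local}, it gives \eqref{short}.

On a unit ball $B$ we may increase $\alpha$ to $q/q_0$, and interpolate $L^{q_2}(B)$ between $L^2(B)$ and $H^1(B)$. This gives
$$\|u(t)\|_{L^{q_0}(B)}^{q_0}\lesssim\|u(t)\|_{L^2(B)}^\delta\|\bu(t)\|_{L^q(B)}^q.$$
Cover each time slice of $\Omega$ by boundedly overlapping unit balls centred in that slice. Summing and integrating in time yields \eqref{nonlin}.
\end{proof}

\begin{lemma}[Exterior interaction Morawetz estimate]\label{morawetz}
Uniformly in $0<\nu\le10^{-3}$,
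\begin{equation}\label{mor}
\int_{\nu^{-2}}^\infty\ \sup_{|z|\ge\nu t/2}\|u(t)\|_{L^2(B(z,2))}^{p+3}\,dt\lesssim1.
\end{equation}
Consequently, for each $\eps>0$ there are only $O_\eps(1)$ integers $k\ge\nu^{-2}$ with $\mu(\Gamma_\nu([k,k+1]))>\eps$.
\end{lemma}

\begin{proof}
Let $\varphi\ge0$ be smooth, supported in $[1,1.1]$, and of integral one. On $[0,\infty)^4\setminus\{0\}$ define
$$\Phi(w):=\int\max_{1\le j\le4}(s_jw_j)\prod_{j=1}^4\varphi(s_j)\,ds.$$
This function is convex, homogeneous of degree one, and non-decreasing in each variable. Put $\Lambda:=\max_jw_j$, and call $w_j$ \emph{active} if $1.1w_j\ge\Lambda$. Locally $\Phi$ depends only on the active variables. Changing variables from $s_j$ to $s_jw_j$ for these shows that $\Phi$ is smooth, and so $|\nabla^k\Phi|\lesssim_k\Lambda^{1-k}$.

For $t\ge\nu^{-2}$ and $x,y\in\R^d$, let $a(t,x,y):=\Phi(w)$ with
$$w_1=\langle x-y\rangle+3|x+y|,\qquad w_2=5|x|,\qquad w_3=5|y|,\qquad w_4=\nu t.$$
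Then $a$ is jointly convex in $(t,x,y)$. We have $\Lambda\ge10^3$ and $|x|,|y|\le\Lambda/5$, whence
$$w_1\le1+\tfrac45\Lambda+4\min(|x|,|y|),\qquad w_1\le1+\tfrac25\Lambda+3|x+y|.$$
So $|x|,|y|,|x+y|\gtrsim\Lambda$ wherever $w_1$ is active. It follows that $a$ is smooth, with bounded derivatives of all positive orders. It also follows that $\nabla_xa=0$ unless $|x|\gtrsim\nu t$, and likewise for $y$.

The operator $(\Delta_x-\Delta_y)^2$ takes two derivatives in $x+y$ and two in $x-y$. Apply it to $a$ by the chain rule. Each derivative of order $k$ of an active $w_j$ that occurs is $O(\Lambda^{1-k})$, except for second derivatives of $\langle x-y\rangle$. These are $O(1)$ and occur at most once in each term. Hence $(\Delta_x-\Delta_y)^2a=O(\Lambda^{-2})$, and by \eqref{Vhyp},
$$\mathcal R:=(\Delta_x-\Delta_y)^2a+2\nabla_xa\cdot\nabla V(x)+2\nabla_ya\cdot\nabla V(y)=O((\nu t)^{-2}).$$

Let $U:=u(t,x)\overline{u(t,y)}$ and $\zeta:=(U,-2i\nabla_xU,2i\nabla_yU)$. The local conservation laws for mass and momentum, whose densities and fluxes lie in $C_tL^1_x$ after the term $\nabla\Delta|u|^2$ is moved onto the weight, give
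\begin{align*}
\partial_t\iint\nabla_{t,x,y}a\cdot\Re(\overline U\zeta)
&=\iint\Hess_{t,x,y}(a)(\zeta,\overline\zeta)-\mathcal R|U|^2\\
&\quad+2\frac{p-1}{p+1}\iint\big(\Delta_xa\,|u(x)|^{p-1}+\Delta_ya\,|u(y)|^{p-1}\big)|U|^2.
\end{align*}
To check the mixed terms, write $\overline u\nabla u=\frac12\nabla\rho+iJ$ with $\rho=|u|^2$. The $xy$ part of the Hessian form is
$$\sum_{k,l}a_{x_ky_l}\big(8J_k(x)J_l(y)-2\partial_k\rho(x)\partial_l\rho(y)\big).$$
The first term is the one produced by the conservation laws. The second cancels, after integration by parts, against the term $-2\Delta_x\Delta_ya$ in $\mathcal R$.

The quantity being differentiated is $O(1)$, and $\int_{\nu^{-2}}^\infty(\nu t)^{-2}dt=1$. By convexity we conclude that
$$\int_{\nu^{-2}}^\infty\iint\Delta_xa\,|u(t,x)|^{p+1}|u(t,y)|^2\,dx\,dy\,dt\lesssim1,$$
with a non-negative integrand. If $|z|\ge\nu t/2$ and $x,y\in B(z,2)$, then only $w_1$ is active. There $a$ is a fixed multiple of $w_1$, and $\Delta_xa\gtrsim1$. H\"older's inequality now gives \eqref{mor}.

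Finally, the mass of $u$ against a smooth bump is Lipschitz in time. So if $\|u(t)\|_{L^2(B(z,1))}>\eps$, then $\|u\|_{L^2(B(z,2))}\ge\eps/2$ for a further time $\gtrsim\eps^2$. This gives the last claim.
\end{proof}

Let $e$ range over the $2d$ vectors $\pm e_1,\dots,\pm e_d$. Fix a real smooth partition of unity $1=\chi_0+\sum_e\chi_e$, where $\chi_0$ is supported in $|\xi|\le2$ and $\chi_e$ is a symbol of order zero supported in $\{|\xi|\ge1,\ \xi\cdot e\ge|\xi|/(2\sqrt d)\}$. For $\lambda>0$, let $P_0,P_e$ be the Fourier multipliers with symbols $\chi_0(\xi/\lambda),\chi_e(\xi/\lambda)$. They are bounded on $L^q$ uniformly in $\lambda$.

Suppose that $\pm x\cdot e\ge0$ and $\pm s\ge0$, with the same sign. For $\xi$ in the support of the symbol of $P_e$, taking the component along $e$ gives $|x+2s\xi|\gtrsim|s||\xi|$. Hence $|x+2s\xi|\ge2\kappa(|x|+|s||\xi|)$ for some $\kappa=\kappa(d)\in(0,1)$. Integrating by parts on each dyadic frequency shell, we find that the kernel $k_s(x,y)$ of $P_ee^{-is\Delta}$ satisfies, for all large $n$,
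\begin{equation}\label{kernel}
|k_s(x,y)|\lesssim_n\lambda^d(\lambda|x|+\lambda^2|s|)^{-n}\quad\text{if }|y|\le\kappa(|x|+\lambda|s|).
\end{equation}

\begin{lemma}[Interior sources]\label{interior}
Let $\pm x\cdot e\ge0$, and let $G$ be the restriction of $\bN$ to a bounded measurable subset of
$$\{(t+s,y):\pm s\ge\tau,\ |y|\le\kappa(|x|+\lambda|s|)\}.$$
For every $n$, the value of $P_e\int e^{-is\Delta}G(t+s)\,ds$ at $x$ is
\begin{itemize}
\item[(i)] $O_n(\lambda^{-2}(\lambda|x|)^{-n})$ if $\tau=0$, $\lambda\le1$ and $\lambda|x|\ge1/16$;
\item[(ii)] $O_{n,\tau}((\lambda|x|+\lambda^2)^{-n})$ if $0<\tau\le1\le\lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{short}, the integral of $|\bN|$ over $B(0,R)$ and a unit time interval is $O((1+R)^d)$. So \eqref{kernel} bounds the expression by a constant times
$$\sum_{k\ge0}\lambda^d\big(\lambda|x|+\lambda^2(\tau+k)\big)^{-n'}\big(1+|x|+\lambda(k+2)\big)^d.$$
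Both claims follow on taking $n'$ large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{exterior}]
By time translation and reversal, it suffices to bound $S(\nu,[0,T])$ uniformly in $T$, where $S(\nu,I):=\|\bu\|_{L^q(\Gamma_\nu(I))}^q$ and $\nu\le10^{-3}$. Put $\lambda:=\nu/16$ and $c:=\kappa/16$.

Let $I=[t_1,t_2]\subset[\nu^{-2},\infty)$. For $j=1,2$, let $z_j$ solve
$$(i\partial_t+\Delta)z_j=1_{\Gamma_{c\nu}(I)}\bN,\qquad z_j(t_j)=\bu(t_j).$$
We claim that on $\Gamma_\nu(I)$,
\begin{equation}\label{inout}
\bu=P_0z_1+\sum_e\big(1_{x\cdot e<0}P_ez_1+1_{x\cdot e\ge0}P_ez_2\big)+O_n(\nu^{-2}(\nu|x|)^{-n}).
\end{equation}
Indeed, let $(t,x)\in\Gamma_\nu(I)$. The difference $\bu-z_j$ is a Duhamel integral over points $(t+s,y)$ with $|y|<c\nu(t+s)\le\kappa(|x|+\lambda|s|)$. Here $s\le0$ for $j=1$ and $s\ge0$ for $j=2$. Lemma \ref{interior}(i) thus handles the terms with $P_e$. For $P_0$ we have $-t\le s\le0$ and $|\xi|\le2\lambda$, so $|x-y+2s\xi|\ge|x|/2$. The kernel is then $O_n(\lambda^d(\lambda|x|)^{-n})$, and the source has integral $O(t|x|^d)=O(\nu^{-1}|x|^{d+1})$. This proves \eqref{inout}.

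The contribution of $Vu$ to the source for $z_j$ is $O(1)$ in $L^1_tL^2_x$, by \eqref{Vhyp}. The Strichartz estimates therefore give
\begin{equation}\label{step}
S(\nu,I)\le C_0\big(1+\|\bF\|_{L^{q'}(\Gamma_{c\nu}(I))}^q\big)+\mathcal E(I),
\end{equation}
with $C_0$ independent of $\nu$ and $I$. The terms $\mathcal E(I)$ come from the error in \eqref{inout}. Over disjoint intervals they sum to $O(\nu^{-n_0})$, where $n_0:=2q+d+2$.

Set $L:=4C_0c^{-2n_0}$, and let $\eps$ be small depending on $L$. Remove from $[0,T]$ the interval $[0,\lceil(c\nu)^{-2}\rceil]$, and also the later unit intervals on which $\mu(\Gamma_{c\nu}([k,k+1]))>\eps$. By \eqref{local} and Lemma \ref{morawetz}, these contribute $O_\eps(\nu^{-2})$ to $S(\nu,[0,T])$. Divide the rest into at most $O_\eps(1)+S(c^2\nu,[0,T])/L$ intervals $I$ with $S(c^2\nu,I)\le L$. On each of them \eqref{nonlin} gives $\|\bF\|_{L^{q'}(\Gamma_{c\nu}(I))}\le1$, by the choice of $\eps$. Summing \eqref{step}, we obtain
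$$\nu^{n_0}S(\nu,[0,T])\le C+\tfrac12(c^2\nu)^{n_0}S(c^2\nu,[0,T]),$$
with $C$ independent of $\nu$ and $T$. The supremum of the left side over $\nu\le10^{-3}$ is finite by \eqref{local}. It is therefore at most $2C$.
\end{proof}

\section{Compactness of the non-radiative part}

We now prove Theorem \ref{compact}. Let $R\ge1$ and $\Omega=\{|x|\ge R+\nu|t-t_0|\}$. Proposition \ref{exterior}, \eqref{nonlin} and \eqref{Vhyp} give
\begin{equation}\label{source}
\|1_\Omega\bN\|_{L^{q'}_{t,x}+L^1_tL^2_x}\lesssim_\nu\mu(\{|x|\ge R\})^\delta+R^{-1}.
\end{equation}

Let $\hat\psi\in C_0^\infty$, and suppose that $|x_0+2s\xi|\ge2\nu s$ for all $s\ge0$ and $\xi\in\operatorname{supp}\hat\psi$. By non-stationary phase, $e^{is\Delta}\psi(\cdot-x_0)$ decays faster than any power of $s$ on $|x|\le1+\nu s$, uniformly in such $x_0$. On the complement, $F$ is bounded in $L^{q'}$ and $V=O_\nu(s^{-2})$. Hence for $T\ge1$,
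\begin{equation}\label{tail}
\int_T^\infty|\langle N(t_0+s),e^{is\Delta}\psi(\cdot-x_0)\rangle|\,ds\lesssim_{\psi,\nu}T^{-1}+\|e^{is\Delta}\psi\|_{L^q([T,\infty)\times\R^d)}.
\end{equation}
The right side tends to zero as $T\to\infty$. Taking $x_0=0$, we see that $\langle e^{-it\Delta}u(t),\psi\rangle$ converges whenever $\hat\psi\in C_0^\infty(\R^d\setminus\{0\})$. By density $u_+$ exists, and similarly so does $u_-$.

\begin{lemma}[No distant concentration]\label{nobubble}
As $R\to\infty$, $\mu(\{|x|\ge R\})\to0$ uniformly over $u\in\mathcal F$.
\end{lemma}

\begin{proof}
Otherwise there are $u_n\in\mathcal F$, times $t_n$, and points $x_n$ with $|x_n|\to\infty$ and $x_n/|x_n|\to\omega$, such that $u_n(t_n,x_n+\cdot)$ has a non-zero weak limit in $H$. By weak continuity, $u_n(t_n+t,x_n+\cdot)\rightharpoonup U(t)$, where $U\ne0$ solves \eqref{nls} with $V=0$. By \cite{gv,nak1}, $e^{-it\Delta}U(t)\to U_\pm$ strongly in $H$ as $t\to\pm\infty$.

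Let $\hat\psi\in C_0^\infty(\{\xi\cdot\omega>0\})$. For large $n$, \eqref{tail} applies with $x_0=x_n$ and a fixed $\nu$. Thus
$$\langle u_n(t_n+T),e^{iT\Delta}\psi(\cdot-x_n)\rangle-\langle e^{it_n\Delta}\phi_+,\psi(\cdot-x_n)\rangle$$
tends to zero as $T\to\infty$, uniformly in $n$. The second term tends to zero as $n\to\infty$: use dispersion along subsequences with $|t_n|\to\infty$, and $|x_n|\to\infty$ along subsequences with $t_n$ bounded. Letting $n\to\infty$ and then $T\to\infty$ gives $\langle U_+,\psi\rangle=0$.

So $\hat U_+$ is supported in $\xi\cdot\omega\le0$. In the same way, $\hat U_-$ is supported in $\xi\cdot\omega\ge0$. Conservation of momentum for $U$ gives
$$\int\xi\cdot\omega\,|\hat U_+|^2\,d\xi=\int\xi\cdot\omega\,|\hat U_-|^2\,d\xi.$$
Both sides must vanish. Hence $U_\pm=0$ and $U=0$, a contradiction.
\end{proof}

For $u\in\mathcal F$ put $v_\pm(t):=u(t)-e^{it\Delta}\phi_\pm$. Duhamel's formula gives
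\begin{equation}\label{duhamel}
v_\pm(t)=\lim_{T\to\pm\infty}i\int_0^Te^{-is\Delta}N(t+s)\,ds\quad\text{weakly in }H.
\end{equation}
We claim that, uniformly in $u\in\mathcal F$ and $t\in\R$,
\begin{align}
\lim_{R\to\infty}\|P_e\bv_\pm(t)\|_{L^2(\pm x\cdot e\ge0,\ |x|\ge R)}&=0\quad\text{for each fixed }\lambda\le1,\label{tight1}\\
\lim_{\lambda\to\infty}\|P_e\bv_\pm(t)\|_{L^2(\pm x\cdot e\ge0)}&=0.\label{tight2}
\end{align}
It suffices to estimate the integrals in \eqref{duhamel} uniformly in $T$.

For \eqref{tight1}, split the source at $|y|=\kappa(R+\lambda|s|)$. The inner part is negligible by Lemma \ref{interior}(i). The outer part is negligible by \eqref{source}, Lemma \ref{nobubble} and the Strichartz estimates.

For \eqref{tight2}, the times $|s|\le\tau$ contribute $O(\tau^\delta)$ by \eqref{short}. The region $|s|\ge\tau$, $|y|\le\kappa\lambda|s|$ is handled by Lemma \ref{interior}(ii). For large $\lambda$ the rest lies in $|y|\ge\kappa\lambda\tau/2+|s|$, where \eqref{source} and Lemma \ref{nobubble} apply again. Now let $\lambda\to\infty$ and then $\tau\to0$.

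We have $v_+-v_-=e^{it\Delta}f$, where $f:=\phi_--\phi_+$ is fixed. Clearly $\|P_e\mathbf f\|_2\to0$ as $\lambda\to\infty$. For fixed $\lambda$,
$$\lim_{R\to\infty}\sup_{t\ge0}\|P_ee^{it\Delta}\mathbf f\|_{L^2(x\cdot e\le0,\ |x|\ge R)}=0,$$
as one sees by approximating $\mathbf f$ by a compactly supported function and using \eqref{kernel} with $s=-t$. So for $t\ge0$, \eqref{tight1} and \eqref{tight2} hold for $v_+$ without the restriction to a half-space.

For each $\lambda\le1$, the functions $(1-P_0)\bv_+(t)$ with $u\in\mathcal F$ and $t\ge0$ are therefore bounded in $L^2$ and tight in both space and frequency. Hence they form a precompact subset of $L^2$. Bernstein's inequality gives $\|P_0v_+(t)\|_X\lesssim\lambda^\delta$, and precompactness in $X$ follows.

Now let $d\ge5$. Fix $\beta$ and $q_1\in(1,2)$ with
\begin{equation}\label{beta}
2<\beta<\min\Big(\frac d2,\frac{d(p-1)}2,\sigma\Big),\qquad\frac1{q_1}=\frac12+\frac\beta d.
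\end{equation}
By Sobolev embedding, $V$ and $|u(t)|^{p-1}$ are bounded in $L^{d/\beta}$. So $\|N(t)\|_{q_1}\lesssim1$. The operator $P_0^2e^{is\Delta}$ maps $L^{q_1}$ to $L^{q_1'}$ with norm $O((\lambda^{-2}+|s|)^{-\beta})$. Pairing the two formulae \eqref{duhamel}, and taking the weak limits one after the other, we get
$$|\langle P_0v_+(t),P_0v_-(t)\rangle|\lesssim\int_0^\infty\!\!\int_0^\infty(\lambda^{-2}+s+s')^{-\beta}\,ds\,ds'\lesssim\lambda^{2\beta-4}.$$
Thus $\|P_0v_+(t)\|_2^2\lesssim\lambda^{2\beta-4}+\|P_0f\|_2$, which tends to zero as $\lambda\to0$. This gives precompactness in $H$, and proves Theorem \ref{compact}.

\section{Virial inequalities}\label{virial-sec}

We turn to Theorem \ref{quasi}. Let $u(0)\in K$, and let $\mathcal O$ be the $X$-closure of the orbit. It is compact in $X$ and bounded in $H$. Let $\Av$ denote integration in $f\in\mathcal O$ against a weak limit, along some sequence $T\to\infty$, of the probability measures $\frac1T\int_0^T\delta_{u(t)}\,dt$.

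Since $2(p+1)>d(p-1)$, both $V$ and $x\cdot\nabla V$ belong to $L^{(p+1)/(p-1)}$. So $\E$ is continuous on $X$, and hence constant on $\mathcal O$. If $d\ge5$, then $\mathcal O$ is also the closure of the orbit in $H$, and $\M$ is constant on it too.

For $a\in C_0^\infty$ the functional $\Vir_a$ is continuous on $X$, and \eqref{virial} gives
\begin{equation}\label{average}
\Av\Vir_a(f)=0.
\end{equation}
For $J\ge0$ put
$$I_J(f):=\int\langle x\rangle^J\big(|\nabla f|^2+|f|^{p+1}\big)+\langle x\rangle^{J-2}|f|^2\,dx.$$
If $\Av I_J<\infty$, then truncation, mollification and dominated convergence extend \eqref{average} to all $a\in W^{4,\infty}_{\mathrm{loc}}$ with
\begin{equation}\label{growth}
|\nabla^ka|\lesssim_a\langle x\rangle^{J+2-k},\qquad0\le k\le4.
\end{equation}
This always applies with $J=0$. The choice $a=|x|^2$ gives
\begin{equation}\label{quadratic}
\Av\Big(2\|\nabla f\|_2^2+d\frac{p-1}{p+1}\|f\|_{p+1}^{p+1}\Big)=\Av\int x\cdot\nabla V\,|f|^2\,dx.
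\end{equation}
The last integral, like $\int V|f|^2$, is $O(\|f\|_{p+1}^2)$. Young's inequality yields first $\E(u)\lesssim1$ and then $\|u(0)\|_X\lesssim1$. This is the first half of Theorem \ref{quasi}. The second half is the case $J=2$ of the next result.

\begin{proposition}[Averaged moments]\label{moments}
If $2\le J<d-2$, then $\Av I_J\lesssim_J1$, uniformly over $u(0)\in K$.
\end{proposition}

\begin{proof}
Write $r=|x|$ and $D=r\partial_r$. For small $\eta>0$ and any $R\ge1$, let
$$b(r):=r^J\big(1+(r/R)^\eta\big)^{-J/\eta},\qquad a(x):=\int_0^rsb(s)\,ds.$$
Then $a$ satisfies \eqref{growth} with $0$ in place of $J$, so \eqref{average} holds. The function $j:=Db/b$ takes values in $[0,J]$ and obeys $Dj=-\eta j(1-j/J)$. Thus $Dj$ and $D^2j$ are $O(\eta)$, and
\begin{gather*}
a''=(1+j)b,\qquad a'/r=b,\qquad\Delta a=(d+j)b,\\
\Delta^2a=\big(j(d+j)(d+j-2)+O(\eta)\big)r^{-2}b.
\end{gather*}
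Expanding $\int a''|\partial_rf+\frac{d+j-2}{2r}f|^2\ge0$ and integrating by parts gives the Hardy inequality
$$4\int a''|\partial_rf|^2\ge\int\big((1+j)(d+j-2)^2-O(\eta)\big)r^{-2}b|f|^2.$$
Moreover,
$$(1+j)(d+j-2)^2-j(d+j)(d+j-2)=(d-2)^2-j^2\ge(d-2)^2-J^2>0.$$
Fix $\eta$ small, and apply the Hardy inequality to all but a small fraction of the Hessian term. With $c,C>0$ independent of $R$, we obtain
$$\Vir_a(f)\ge c\int b\big(|\nabla f|^2+|f|^{p+1}+r^{-2}|f|^2\big)-C\int b\langle x\rangle^{-\sigma}|f|^2.$$
Outside a fixed ball the last term is absorbed by the term $r^{-2}b|f|^2$, because $\sigma>2$. Inside that ball $b\lesssim1$, and it is absorbed by $b|f|^{p+1}$ up to an error $O(1)$. Apply \eqref{average} and let $R\to\infty$. Monotone convergence gives
$$\Av\int r^J\big(|\nabla f|^2+|f|^{p+1}+r^{-2}|f|^2\big)\lesssim_J1.$$
The bound in $X$ takes care of the unit ball.
\end{proof}

Theorems \ref{main} and \ref{alldim} are now proved.

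\section{Ground states and sharpness}\label{ground-sec}

Suppose that $-\Delta+V$ has a negative eigenvalue. We recall the standard construction of ground states, for which it is enough that $V\in C^1$ tends to zero at infinity. The functional $\E$ is weakly lower semicontinuous on $H$, so it attains a negative minimum on $\{\M\le m\}$ for each $m>0$. The map $\rho\mapsto\E(\sqrt\rho)$ is strictly convex, so there is a unique non-negative minimiser $Q_m$. It is radial if $V$ is. By elliptic regularity and the strong maximum principle, it is a positive $C^2$ solution of
\begin{equation}\label{elliptic}
-\Delta Q+VQ+Q^p+\omega Q=0
\end{equation}
for some $\omega\ge0$. Thus $e^{i\omega t}Q_m$ solves \eqref{nls}. We also set $Q_0:=0$.

Suppose that $\sup_m\M(Q_m)<\infty$. Then for all large $m$ the function $Q_m$ equals a fixed $Q_*\in H$. This is the unique non-negative minimiser of $\E$ on $H$, and it solves \eqref{elliptic} with $\omega=0$. Put $m_*:=\M(Q_*)$. We have
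\begin{equation}\label{fullmass}
\M(Q_m)=m\quad\text{for }0\le m\le m_*,
\end{equation}
since otherwise moving $Q_m^2$ slightly towards $Q_*^2$ would lower the energy.

Under \eqref{Vhyp} we also have, for large $|x|$,
\begin{equation}\label{lower}
Q_*(x)\gtrsim|x|^{-k},\qquad k:=\max(d/2,d-2).
\end{equation}
To see this, let $h:=r^{-k}+r^{-k-\delta}$ with $\delta$ small. Then $\Delta h\gtrsim_\delta r^{-k-\delta-2}$. Since $\sigma>2$ and $k(p-1)>2$, there is $R$ such that $\Delta(\eps h)\ge|V|\eps h+(\eps h)^p$ for $r\ge R$ and $0<\eps\le1$. The reverse inequality holds for $Q_*$. Choose $\eps$ with $\eps h\le Q_*$ on $r=R$. As $\eps h-Q_*$ cannot have a positive interior maximum, \eqref{lower} follows.

\begin{proof}[Proof of Proposition \ref{sharp}]
Suppose that the masses $\M(Q_m)$ are bounded. If $d\le4$, then \eqref{lower} contradicts $Q_*\in L^2$.

In the second case, take $k=d/2$ in the definition of $h$, and let $h_0:=r^{-(d-2)/2}$. For large $r$,
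$$(\Delta-V)h=\delta(2+\delta)r^{-k-\delta-2}\ge h^p,\qquad(\Delta-V)h_0=-r^{-2}h_0.$$
Choose $R$ and $\eps$ as before. If $(\eps h-Q_*)/h_0$ were positive somewhere in $r>R$, it would attain a positive maximum $s$. At that point $\eps h-Q_*-sh_0$ would have a zero maximum and a positive Laplacian, which is impossible. So again $Q_*\gtrsim r^{-d/2}$, a contradiction.

Finally, $\liminf_{t\to\infty}\|e^{i\omega t}Q_m-e^{it\Delta}u_+\|_2\ge\|Q_m\|_2$ for every $u_+$, because free waves tend weakly to zero. This rules out a bounded attractor.
\end{proof}

\section{A Liouville theorem for shallow wells}

We now prove Theorem \ref{resolution}. In this section constants are uniform in $\gamma$ unless we say otherwise, and $o(1)$ refers to the limit $\gamma\downarrow\gamma_0$. Let $W$ be supported in $B_0=B(0,r_0)$, and put $\HH:=-\Delta-\gamma_0W\ge0$.

The infimum $\gamma_0=\inf\|\nabla f\|_2^2/\int W|f|^2$ is attained in $\dot H^1$ by a positive function $\phi$. It is unique up to scalars, and hence radial. Outside $B_0$ it is a multiple of $r^{2-d}$, so we can normalise $\|\phi\|_2=1$. Then $\phi$ spans the kernel of $\HH$. For a potential in $C_0^\infty$ there are no positive eigenvalues and no singular continuous spectrum, and the wave operators are complete \cite{rs}. Hence
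\begin{equation}\label{complete}
e^{-it\Delta}e^{-it\HH}f\text{ converges strongly in }L^2\text{ as }t\to\infty,\text{ for all }f\perp\phi.
\end{equation}

The ground states lie in $K$, so by Theorem \ref{main} the state $Q_*$ exists. Pairing \eqref{elliptic} with $Q_m$ and using $\HH\ge0$ gives $\|Q_m\|_{p+1}^{p+1}\le(\gamma-\gamma_0)\int WQ_m^2$. Thus $\|Q_m\|_{p+1}=o(1)$. Also $-\Delta Q_m\le\gamma WQ_m$. Local boundedness of subsolutions on $B_0$, and the maximum principle outside $B_0$, then give
\begin{equation}\label{upper}
Q_m(x)\lesssim\|Q_m\|_{L^2(2B_0)}\langle x\rangle^{2-d}.
\end{equation}
In particular $\|Q_*\|_\infty=o(1)$ and $m_*=o(1)$.

Write
$$\Theta:=(p-1)Q_*^{p-1},\qquad\Delta_*:=\Delta+2\nabla\log Q_*\cdot\nabla.$$

\begin{lemma}[An adapted weight]\label{weight}
For $\gamma$ close to $\gamma_0$ there are a smooth convex radial function $a$, satisfying \eqref{growth} with $J=d-4$, and a constant $c>0$ such that
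$$(\Theta-\Delta_*)\Delta_*a=c.$$
\end{lemma}

\begin{proof}
Continuous dependence for the radial ODE gives $Q_*/Q_*(0)\to\phi/\phi(0)$ in $C^1_{\mathrm{loc}}$. Let $\eps:=\Theta(0)=o(1)$. Then $\Theta\sim\eps$ on $B_0$. By \eqref{upper}, $\Theta\lesssim\eps\langle r\rangle^{-\sigma_1}$ with $\sigma_1:=(d-2)(p-1)>2$. Put
$$\varrho:=r^{d-1}Q_*^2/Q_*(0)^2,\qquad\ell:=D\varrho/\varrho,$$
so that $\Delta_*g=\varrho^{-1}(\varrho g')'$ for radial $g$. For $r\ge r_0$ the function $r^{d-1}Q_*'$ is increasing, and it is negative because $Q_*\to0$. So $Q_*(r)=\int_r^\infty|Q_*'|\le r|Q_*'(r)|/(d-2)$, which means that
\begin{equation}\label{ell}
\ell\le3-d\quad\text{for }r\ge r_0.
\end{equation}

We first solve
$$g(r)=1+\int_0^r\frac1{\varrho(s)}\int_s^\infty(c_g-\Theta g)\varrho\,d\tau\,ds,\qquad c_g:=\frac{\int_0^\infty\Theta g\varrho}{\int_0^\infty\varrho},$$
in the norm $\|g\|:=\sup\langle r\rangle^{-2}|g|$. The inner integral is $O(\eps\|g\|s\varrho(s))$. For $s\ge r_0$ this follows from \eqref{ell}. For $s\le r_0$ it holds because the integral equals $-\int_0^s(c_g-\Theta g)\varrho$. The contraction principle gives a solution with $g=1+O(\eps r^2)$ and $g'=O(\eps r)$. It satisfies $(\Theta-\Delta_*)g=c$, where $c:=c_g\sim\eps$. Since $|\Theta g|\lesssim\eps\langle r\rangle^{2-\sigma_1}$, we have $g'>0$ outside a ball independent of $\gamma$. Hence $g>0$ everywhere.

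Define $a$ by $a(0)=0$ and $a'=\varrho^{-1}\int_0^rg\varrho$. Then
$$\Delta_*a=g,\qquad a'\ge0,\qquad a''=g-\ell a'/r.$$
Both $g$ and $a$ are smooth on $\R^d$ by elliptic regularity.

In checking \eqref{growth}, constants may depend on $\gamma$. By \eqref{lower} and \eqref{upper}, $\varrho\sim r^{3-d}$ at infinity, so $a'=O(r^{d-3})$. Since $|Q_*'|\lesssim r^{1-d}$, the function $P=DQ_*/Q_*$ is bounded. For $r\ge r_0$ it obeys $DP=r^2Q_*^{p-1}-P^2-(d-2)P$. So $\ell=d-1+2P$, $D\ell$ and $D^2\ell$ are bounded, as is $g''=\Theta g-c-\ell g'/r$. Differentiating the formula for $a''$ twice now gives \eqref{growth}.

It remains to show that $a''\ge0$. For $r\ge r_0$ this follows from \eqref{ell}. On $[0,r_0]$, $a''$ converges uniformly to
$$a_0'':=1-\frac{\ell_0}{r\varrho_0}\int_0^r\varrho_0,\qquad\text{where }\varrho_0:=r^{d-1}\phi^2,\quad\ell_0:=D\varrho_0/\varrho_0.$$
Differentiating the Riccati equation for $D\phi/\phi$ gives
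$$D(r^{d-2}\phi^2D\ell_0)=-2\gamma_0r^{d-2}\phi^2D(r^2W).$$
By the hypothesis on $W$, the function $r^{d-2}\phi^2D\ell_0$ first decreases and then increases. It vanishes at $0$ and for $r\ge r_0$, so it is non-positive. Thus $\ell_0$ is non-increasing, with $\ell_0(0)=d-1$. If $\ell_0(r)\le0$, then $a_0''(r)\ge1$. Otherwise we use $\varrho_0(s)\le\varrho_0(r)(s/r)^{\ell_0(r)}$ for $s\le r$, which gives $a_0''(r)\ge1/(1+\ell_0(r))\ge1/d$. Hence $a''>0$ for $\gamma$ close to $\gamma_0$.
\end{proof}

\begin{proposition}[Sharp mass bound]\label{massbound}
For $\gamma$ close to $\gamma_0$, every $f_0\in K$ satisfies $\M(f_0)\le m_*$ and $\|f_0\|_H^2\lesssim\M(f_0)$.
\end{proposition}

\begin{proof}
Let $a,c$ be as in Lemma \ref{weight}, and write $f=Q_*w$. For $f\in C_0^\infty$, expanding $\nabla f$ and integrating the cross term by parts gives
\begin{multline*}
\int4\Hess(a)(\nabla f,\overline{\nabla f})-\Big(\Delta^2a+2\nabla a\cdot\nabla\frac{\Delta Q_*}{Q_*}\Big)|f|^2\\
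=\int\big(4\Hess(a)(\nabla w,\overline{\nabla w})-\Delta_*^2a\,|w|^2\big)Q_*^2.
\end{multline*}
Indeed, with $\psi=\log Q_*$ and repeated indices summed, the coefficient of $-|f|^2$ on either side is
$$\Delta^2a+4\nabla\Delta a\cdot\nabla\psi+4a_{kl}(\psi_{kl}+\psi_k\psi_l)+2\nabla a\cdot\nabla(\Delta\psi+|\nabla\psi|^2).$$
Now $V=\Delta Q_*/Q_*-Q_*^{p-1}$, and $2\nabla a\cdot\nabla Q_*^{p-1}=\Theta(\Delta_*a-\Delta a)$. So Lemma \ref{weight} gives
$$\Vir_a(f)-c\M(f)=\int\Big[4\Hess(a)(\nabla w,\overline{\nabla w})+\Theta\Delta a\Big(\frac2{p+1}|w|^{p+1}-|w|^2\Big)\Big]Q_*^2.$$
Since $|\nabla\psi|\lesssim_\gamma\langle x\rangle^{-1}$ and $\Theta\lesssim\langle x\rangle^{-2}$, this extends by density to all $f$ with $I_{d-4}(f)<\infty$. As $a$ is convex, the integrand is minimised pointwise by $w\equiv1$. Hence
$$\Vir_a(f)-c\M(f)\ge\Vir_a(Q_*)-cm_*.$$

By Proposition \ref{moments} with $J=d-4$, the identity \eqref{average} holds for this weight on every orbit in $K$. The stationary orbit $\{Q_*\}$ gives $\Vir_a(Q_*)=0$. Averaging over the orbit of $f_0$ then gives $\M(f_0)\le m_*$. Finally, \eqref{quadratic} implies $\E(f_0)\lesssim\M(f_0)$, and so $\|f_0\|_H^2\lesssim\M(f_0)$.
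\end{proof}

Since $d\ge9$, we may require $\beta<\frac d2-2$ in \eqref{beta}. Then $\langle x\rangle^{2-d}$ belongs to $Z:=L^{q_1}\cap L^{2d/(d+2)}$. Define
$$\|w\|_{\mathcal Y}:=\sup_t\|w(t)\|_2+\sup_t\|w\|_{L^2([t,t+1];L^{2^*})},\qquad\|G\|_{\mathcal Z}:=\sup_t\|G\|_{L^2([t,t+1];Z)}.$$

\begin{lemma}[Linear rigidity]\label{linear}
If $w\in C(\R;H)$ has precompact range and $(i\partial_t-\HH)w=G$, then
$$\|w\|_{\mathcal Y}\lesssim\|G\|_{\mathcal Z}+\sup_t|\langle w(t),\phi\rangle|.$$
\end{lemma}

\begin{proof}
Let $\tilde G:=G-\gamma_0Ww=(i\partial_t+\Delta)w$. By precompactness, $w(t)$ is given by both formulae \eqref{duhamel}, with $\tilde G$ in place of $N$. Let $h_k:=\int_k^{k+1}e^{-is\Delta}\tilde G(t+s)\,ds$. The dispersive and endpoint Strichartz estimates give $|\langle h_k,h_l\rangle|\lesssim\langle k-l\rangle^{-\beta}\|\tilde G\|_{\mathcal Z}^2$. Summing over $k\ge0>l$ bounds $\|w(t)\|_2^2$. Another use of the endpoint estimate then gives
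$$\|w\|_{\mathcal Y}\lesssim\|\tilde G\|_{\mathcal Z}\lesssim\|G\|_{\mathcal Z}+\sup_t\|w\|_{L^2([t,t+1]\times B_0)}.$$

Suppose the lemma fails. After translating in time, we find $w_n$ and $G_n$ with
$$\|w_n\|_{\mathcal Y}=1,\qquad\|G_n\|_{\mathcal Z}\to0,\qquad\|w_n\|_{L^2([0,1]\times B_0)}\gtrsim1,$$
and $w_n(0)\rightharpoonup f$ in $L^2$, where $f\perp\phi$. By the Strichartz and Gronwall inequalities, $w_n(t)-e^{-it\HH}w_n(0)\to0$ in $L^2$, locally uniformly in $t$. By local smoothing \cite{cs} and Duhamel's formula, $e^{-it\HH}$ maps $L^2$ to $L^2([0,1];H^{1/2}_{\mathrm{loc}})$. The Aubin--Lions lemma shows that it is compact as a map into $L^2([0,1]\times B_0)$. Therefore $f\ne0$.

On the other hand, for Schwartz $\psi$ and $T\ge1$,
$$|\langle w_n(T),e^{iT\Delta}\psi\rangle|\le\int_T^\infty|\langle\tilde G_n(t),e^{it\Delta}\psi\rangle|\,dt\lesssim_\psi T^{1-\beta}.$$
Letting $n\to\infty$, we see that $e^{-iT\Delta}e^{-iT\HH}f\rightharpoonup0$ as $T\to\infty$. By \eqref{complete} this forces $f=0$, a contradiction.
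\end{proof}

\begin{proof}[Proof of Theorem \ref{resolution}]
Let $u(0)\in K$ have mass $m>0$. By Proposition \ref{massbound} and \eqref{fullmass}, $m\le m_*$ and $Q:=Q_m$ also has mass $m$. By \eqref{upper}, $\|Q\|_Z\lesssim\sqrt m$. Write the equation as
$$(i\partial_t-\HH)u=\NN(u),\qquad\NN(f):=|f|^{p-1}f-(\gamma-\gamma_0)Wf.$$
Elements of $K$ have norm $o(1)$ in $H$. So the H\"older and Sobolev inequalities give, for $f_1,f_2\in K$,
\begin{equation}\label{lipschitz}
\begin{split}
\|\NN(f_1)-\NN(f_2)\|_{q_1}&\le o(1)\|f_1-f_2\|_2,\\
\|\NN(f_1)-\NN(f_2)\|_{2d/(d+2)}&\le o(1)\|f_1-f_2\|_{2^*}.
\end{split}
\end{equation}

Let $\Pi$ be the orthogonal projection onto $\phi^\perp$. It commutes with $\HH$ and is bounded on $Z$. Apply Lemma \ref{linear} to $\Pi u$, and use \eqref{lipschitz} with $f_2=0$. This gives $\sup_t\|\Pi u(t)\|_2=o(\sqrt m)$. The same argument for $e^{i\omega t}Q$ gives $\|\Pi Q\|_2=o(\sqrt m)$. Hence we may write
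$$\langle u(t),\phi\rangle=z(t)e^{i\theta(t)},\qquad\langle Q,\phi\rangle=z_Q,$$
where $z(t)$ and $z_Q$ are positive and equal to $(1+o(1))\sqrt m$, and $\theta$ is $C^1$.

Put $w:=u-e^{i\theta}Q$. Because $u$ and $Q$ have the same mass,
\begin{equation}\label{slave}
|\langle w,\phi\rangle|=|z-z_Q|=\frac{\big|\|\Pi u\|_2^2-\|\Pi Q\|_2^2\big|}{z+z_Q}\le o(1)\|w\|_2.
\end{equation}
Pairing the equations for $u$ and $Q$ with $\phi$ gives
$$-\dot\theta z=\Re\langle\NN(e^{-i\theta}u),\phi\rangle,\qquad-\omega z_Q=\langle\NN(Q),\phi\rangle.$$
By \eqref{lipschitz} and \eqref{slave}, it follows that $\omega=o(1)$ and $\sqrt m\,|\dot\theta-\omega|\le o(1)\|w\|_2$. Finally,
$$(i\partial_t-\HH)w=\NN(u)-\NN(e^{i\theta}Q)+(\dot\theta-\omega)e^{i\theta}Q.$$
The right side has norm at most $o(1)\|w\|_{\mathcal Y}$ in $\mathcal Z$. Lemma \ref{linear} and \eqref{slave} yield $\|w\|_{\mathcal Y}\le o(1)\|w\|_{\mathcal Y}$, uniformly in $u$. So $w=0$ when $\gamma$ is close to $\gamma_0$. This identifies $K$.

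Now let $u$ be any solution. Since $e^{-it\Delta}u(t)\rightharpoonup u_+$, the mass of $u(t)-e^{it\Delta}u_+$ tends to $m:=\M(u)-\M(u_+)$. By Theorem \ref{main} this difference approaches the set of elements of $K$ with mass $m$, which is $\{e^{i\theta}Q_m:\theta\in\R\}$.
\end{proof}

\section{Remarks and possible generalisations}

The main question left open is whether $K$ consists of bound states for general $V$. A deep well may carry excited states and internal modes, and the contraction argument above does not address these. In Theorem \ref{resolution}, the restriction $d\ge9$ comes from the requirement $\langle x\rangle^{2-d}\in Z$. The proof of Proposition \ref{massbound} needs only $d\ge7$.

For $d\le4$, Proposition \ref{sharp} excludes an attractor that is bounded in $H$. It does not exclude convergence in $H$ to the unbounded set $K$. Our proof gives precompactness in $H$ away from frequency zero, so the only possible obstruction is mass that escapes with vanishing frequency. We do not know whether this happens, nor whether the whole of $K$ is precompact in $X$ in these dimensions.

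We have not treated the mass-critical and energy-critical exponents. The strict inequalities on $p$ are used, in particular, in \eqref{nonlin}, \eqref{short} and \eqref{beta}.

\end{document}
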